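\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\tF}{\widetilde F}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}

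\title[ACI systems with quadratic Hamiltonians]
{Algebraic integrable systems with quadratic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to isogeny, the complete algebraic integrable systems whose Hamiltonians are homogeneous of degree two. They are products of rank two Hitchin systems and of members of three exceptional families, one of which is parametrized by the smooth cubic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Many of the best known algebraic completely integrable systems (aci systems, see \cite{AMV,DM}) have constants of motion which are all homogeneous of degree two in the momenta. This is so for the rank two Hitchin system \cite{Hi} and its parabolic versions, for the nilpotent leaves of Beauville's system of $2\times2$ matrices \cite{B}, and for the cotangent bundle of an intersection of two quadrics \cite{BEHLV}. In each case the Liouville tori come from a family of spectral curves. Further aci systems are usually obtained by operating on such curves; for instance, Inoue, Vanhaecke and Yamazaki \cite{IVY} reduce Beauville's system by an automorphism. This leaves open the inverse problem of determining which aci systems exist, and whether they must come from curves at all. In this paper we solve it for quadratic Hamiltonians. We allow any number of degrees of freedom and any polarization, and we assume neither a Lax equation nor that the tori are Jacobians or Prym varieties.

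We consider systems whose momentum map takes values in a vector space $B$ of dimension $r$, with a $\C^*$-action under which the symplectic form has weight one and the momentum map has weight two. We ask that the system be \emph{complete}, a condition which holds whenever the momentum map is a projective morphism outside a subset of $B$ of codimension two. Such a system is determined up to isogeny by its action variables (see \S\ref{sec:def}). Here are four families of examples. In the first three, $B$ is a space of quadratic differentials on a smooth projective curve $C$, and the action variables are the periods of $\sqrt q$ for $q\in B$. When $C$ is a plane curve, $\Omega$ denotes its Poincar\'e residue form.

\begin{enumerate}
\item[(A)] \emph{Hitchin systems.} The curve $C$ has genus $g$, the divisor $P$ consists of $k$ distinct points, and $B=H^0(C,K_C^2(P))$, with $r=3g-3+k>0$.
\item[(G)] \emph{Type $G_2$, with $r=2$.} Given forms $h$ and $R$ of degrees $1$ and $3$ in $(y_1,y_2)$, we put
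$$C:\ x^3-3h^2x=2R,\qquad B=\langle y_1,y_2\rangle\,\frac{\Omega^2}{x+2h}.$$
\item[(F)] \emph{Type $F_4$, with $r=2$.} Given $l=c_1x_1+c_2x_2+c_3x_3$, we put
\begin{gather*}
C:\ c_1x_1(x_2^3-x_3^3)+c_2x_2(x_3^3-x_1^3)+c_3x_3(x_1^3-x_2^3)=0,\\
B=\langle x_1^3+x_2^3+x_3^3,\ x_1x_2x_3\rangle\,\frac{\Omega^2}{l}.
\end{gather*}
\item[(S)] \emph{Cubic surfaces, with $r=4$.} Given a smooth cubic surface $f(y)=0$ in $\bP^3$, let $B$ be the space of linear forms in $y$. For $b\in B$, consider the cubic threefold $f(y)=b(y)z^2$ in $\bP^4$. The action variables are the periods of
$$\Res\frac{b\,\Omega_4}{(f-bz^2)^2},$$
where $\Omega_4$ is the standard twisted volume form of $\bP^4$. The Liouville torus is the part of the intermediate Jacobian which is odd under $z\mapsto-z$.
\end{enumerate}

Our main result (Theorem \ref{thm:main}) says that this list is exhaustive:
\begin{equation}\label{eq:main}
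\begin{gathered}
\text{\it Every complete quadratic aci system is isogenous to}\\
\text{\it a product of systems of types {\rm(A), (G), (F)} and {\rm(S)}.}
\end{gathered}
\end{equation}
In particular, an indecomposable system with $r\ne2,4$ is isogenous to a Hitchin system.

The curves (G) are those of the flex locus of McMullen, Mukamel and Wright \cite{MMW}. The curves (F) were discovered by Lam \cite{La}, who also constructed the integrable systems (G) and (F) inside Hitchin systems. The Abelian fourfolds in (S) are studied in \cite{CZ}. The fact that they form an integrable system appears to be new; it is reminiscent of the system which Donagi and Markman attach to a cubic fourfold \cite{DM}.

Earlier classification results start from additional structure. Hurtubise \cite{Hu} recovers a symplectic surface from a system of Jacobians satisfying a rank condition. Argyres and Martone \cite{AM} list the scale invariant systems given by genus two curves with polynomial coefficients, and their quadratic solution is (A) with $(g,k)=(0,5)$. Cecotti and Vafa \cite{CV} classify a related class of supersymmetric field theories, assuming that there is a BPS quiver. Totally geodesic subvarieties of moduli spaces of curves, for which we refer to \cite{Be,La,TG}, give rise to quadratic systems, but there the curve is given in advance. Our analysis in \S\S\ref{sec:hit}--\ref{sec:two}, where a curve has already been found, is parallel to that classification problem and does not use its results.

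Section 2 contains the definitions and a product decomposition. In Section 3 we integrate the action variables along the affine lines of $B$. The key observation is that, for quadratic Hamiltonians, these integrals have finite monodromy. Section 4 produces a Weyl group from this monodromy and restricts it by reduction modulo two. The Fourier transform of the Picard--Fuchs equations is supported on the cone over a projective variety $Y$. The case where $Y$ is a curve leads to (A), (G) and (F) in Section 5, and the remaining case leads to (S) in Section 6. The proof of \eqref{eq:main} is assembled in Section 7. An appendix verifies the existence of type (F).

\section{Quadratic systems and their action variables}

\subsection{Definitions}\label{sec:def}
Let $B$ be a complex vector space of dimension $r$ and let $D\subset B$ be the zero set of a nonzero homogeneous polynomial. A \emph{quadratic system} is a holomorphic symplectic manifold $(M,\omega)$ with a smooth projective map $H:M\to B\setminus D$, whose fibers are connected and Lagrangian, and with a $\C^*$-action such that $t^*\omega=t\omega$ and $H(t\cdot x)=t^2H(x)$.

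Put $\bV:=R^1H_*\Q$ and $\cV:=\bV\otimes\cO$, and let $F\subset\cV$ be the Hodge bundle. We write $\p_\xi$ for the Gauss--Manin derivative in the direction $\xi\in B$. A section is homogeneous of degree $\beta$ if all its periods are. Contracting $\omega$ with the generator of the action gives a primitive of $\omega$, whose restrictions to the fibers form a section $\lambda$ of $F$. By Cartan's formula,
\begin{equation}\label{eq:lambda}
\begin{gathered}
\lambda\text{ is homogeneous of degree }1/2,\text{ and}\\
\xi\mapsto\p_\xi\lambda\text{ is an isomorphism }B\otimes\cO\to F.
\end{gathered}
\end{equation}
Hence $\bV$ has monodromy $-1$ along the rays $\C^*b$. The periods of $\lambda$ over rational cycles are the \emph{action variables}. Conversely, a polarized integral variation of Hodge structure of weight one, with a section satisfying \eqref{eq:lambda}, defines a quadratic system: one divides $T^*(B\setminus D)$ by the differentials of the integral periods.

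Two systems are \emph{isogenous} if a linear isomorphism of their bases identifies their $\Q$-spaces of action variables. By \eqref{eq:lambda}, no nonzero real cycle has an identically vanishing period. So the action variables determine $(\bV,F,\lambda)$, and isogenous systems have isogenous fibers.

Near a smooth point of $D$, with local equation $x_1=0$, let $\cV^{>\alpha}$ be the sheaf of sections whose periods are $O(|x_1|^{\alpha+\e})$ on sectors, for some $\e>0$. By \cite{Sch}, $\tF:=F\cap\cV^{>-1}$ is a subbundle of $\cV^{>-1}$. It consists of the sections of $F$ whose Hodge norm is locally square integrable.

\begin{defn}
A quadratic system is \emph{complete} if \eqref{eq:lambda} extends to an isomorphism $B\otimes\cO\to\tF$ at the general point of each component of $D$.
\end{defn}

\begin{remark}\
\begin{enumerate}
\item Suppose that $H$ extends, over the general points of $D$, to a projective Lagrangian fibration of a symplectic manifold. Then the system is complete. Indeed, $R^1H_*\cO$ is dual to $\tF$ \cite[Thm.~2.6]{Ko}, and $\omega$ and the polarization identify it with $\Omega^1_B$ by Matsushita's theorem (see \cite{Sn} for the noncompact case).
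\item If the Hamiltonians all have weight $e\geq3$, the monodromy along the rays acts on $F$ and on its conjugate by different scalars, so the fibers do not vary (cf.~\cite{CDMM}). The same conclusion holds for complete systems with $e=1$, because $\tF$ then has degree zero on $\bP(B)$. Thus $e=2$ is the only homogeneous case in which the Liouville tori vary.
\end{enumerate}
\end{remark}

\subsection{Local monodromy and products}

\begin{lemma}\label{lem:local}
For a complete system, the monodromy $T$ around a component of $D$ is the identity on a symplectic subspace of dimension $2r-2$.
\end{lemma}
\begin{proof}
Take local coordinates with $D=\{x_1=0\}$. Integrating $\p_1\lambda\in\cV^{>-1}$ gives $\lambda=\lambda_0(x_2,\dots,x_r)+\lambda_+$, where $\lambda_0$ is $T$-invariant and $\lambda_+\in\cV^{>0}=x_1\cV^{>-1}$. By completeness, $\p_2\lambda_0,\dots,\p_r\lambda_0$ are independent invariant vectors in the limit Hodge filtration. The invariant vectors form a mixed Hodge structure of weights $0$ and $1$ \cite{Sch}. Its weight one part, on which the polarization is nondegenerate, therefore has dimension at least $2r-2$.
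\end{proof}

If $T=1$, the variation and \eqref{eq:lambda} extend across the component, and we remove that component from $D$. We call a system \emph{indecomposable} if $\bV$ is a simple variation of Hodge structure.

\begin{lemma}\label{lem:product}
A complete system is isogenous to a product of indecomposable complete systems.
\end{lemma}
\begin{proof}
By Hartogs' theorem,
\begin{equation}\label{eq:sections}
\begin{gathered}
\text{the sections of $\tF$ of degree $-1/2$ are the $\p_\xi\lambda$, $\xi\in B$,}\\
\text{and there are no nonzero sections of lower degree.}
\end{gathered}
\end{equation}
So a decomposition $\bV=\bV_1\oplus\bV_2$ induces $B=B_1\oplus B_2$ and $\lambda=\lambda_1+\lambda_2$, with $\p_\xi\lambda_i=0$ for $\xi\in B_j$, $j\ne i$. The periods of $\lambda_i$, which determine $\bV_i$, are thus functions on $B_i$. They define a complete system on $B_i$.
\end{proof}

If $r=1$, the action variables are the periods of $\sqrt b\,dz$ on a fixed elliptic curve. This is (A) with $(g,k)=(1,1)$. From now on, unless stated otherwise, \emph{the system is complete and indecomposable, and $r\geq2$}.

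\section{Integration along lines and the Fourier transform}

\subsection{Integration along lines}
Let $p\in B\setminus D$ and $w\in B$ be such that the affine line $\ell=\{w+tp\}$ meets $D$ transversally. We put
$$U=U_{p,w}:=H^1(\ell,j_*\bV),\qquad m:=\dim U,$$
where $j$ is the inclusion of $\ell\setminus D$. The monodromy at $t=\infty$ is $-1$, so $U$ is also the cohomology of the completed line. By Zucker's theorem \cite{Z}, it is computed by square integrable forms and carries a polarized Hodge structure of weight two. Its $(2,0)$-part consists of the square integrable holomorphic one-forms with values in $F$.

\begin{lemma}\label{lem:11}
Consider any quadratic system for which the $\p_\xi\lambda$ are sections of $\tF$. It is complete if and only if $U$ is of type $(1,1)$ for general $(p,w)$.
\end{lemma}
\begin{proof}
The $\p_\xi\lambda$ have degree $-1/2$. Hence the forms $\p_\xi\lambda\,dt$ generate a subsheaf $\cO(-1)^r$ of the rank $r$ bundle on $\bP^1$ of square integrable holomorphic one-forms with values in $F$, and the two sheaves agree at infinity. Completeness means that they agree everywhere. A strictly larger bundle has positive Euler characteristic, so this is equivalent to $U^{2,0}=0$.
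\end{proof}

The monodromy of $U$ thus preserves a lattice and a definite form $(\cdot,\cdot)$, so it is \emph{finite}. We fix a general pair $(p,w)$, spanning a plane $\Pi\subset B$, and define two subgroups of $O(U)$:
\begin{itemize}
\item $\Gamma$ is the monodromy group when $(p,w)$ moves among the bases of $\Pi$;
\item $G$ is the monodromy group when $p$ is fixed and $w$ moves in $B/\C p$.
\end{itemize}
Let $s(w)\in U_\C$ be the class of $\lambda(w+tp)\,dt$. It is homogeneous of degree $3/2$ on $B/\C p$, and $\p_\xi s$ is the class of $\p_\xi\lambda\,dt$. Scaling $w$ shows that $-1\in G$.

\begin{lemma}\label{lem:bounded}
The vectors $\p_\xi s$ are bounded when $w$ stays in a bounded set. The sections $\p_\xi\lambda$ are locally square integrable on all of $B$.
\end{lemma}
\begin{proof}
Choose $t_0$ such that $w+tp\notin D$ for $|t|\geq t_0$ and all $w$ in a given compact set. On $|t|\geq t_0$ the monodromy is $-1$, so $\p_\xi\lambda\,dt$ has a unique primitive $\phi$, which is holomorphic in $(w,t)$. Let $\chi$ be a smooth function which is $0$ for $|t|\leq t_0$ and $1$ for $|t|\geq2t_0$. Then $\eta:=\p_\xi\lambda\,dt-d(\chi\phi)$ is a closed square integrable representative of $\p_\xi s$.

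The pairing $\int\langle\eta\wedge\bar\eta\rangle$ has opposite signs on the types $(1,1)$ and $(2,0)$. The class of $\eta$ has type $(1,1)$, whereas $\eta$ itself has type $(2,0)$ on $|t|\leq t_0$. With suitably normalized norms we get
$$\|\p_\xi s\|^2+\int_{|t|\leq t_0}\|\p_\xi\lambda\|^2\,|dt|^2
=\pm\int_{t_0\leq|t|\leq2t_0}\langle\eta\wedge\bar\eta\rangle.$$
The right hand side is bounded uniformly in $w$. Both statements follow.
\end{proof}

\subsection{The Fourier transform}
Let $\cM$ be the intermediate extension of $\cV$ to $B$, viewed as a module over the Weyl algebra. It contains the homogeneous sections of $F$ which are locally square integrable on $B$, because these belong to its lowest Hodge piece \cite{Sa}. By Lemma \ref{lem:bounded} and Euler's identity, $\lambda\in\cM$. The Fourier transform $\cN$ is the same space viewed as a module on $B^*$, the linear function $\xi\in B$ acting by $\p_\xi$. We use two known facts about regular holonomic modules with monodromy $-1$ along the rays.

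\begin{enumerate}
\item[(i)] (Brylinski \cite{Br}.) The Fourier transform is an equivalence on such modules. On perverse sheaves it is defined over $\Q$, and its stalk at $y\ne0$ is, up to a shift, the cohomology of the hyperplane $\{y=1\}$ with coefficients in the given sheaf. These modules have no local cohomology at the origin.
\item[(ii)] (Katz \cite[\S2.9, \S3.3]{Ka}; see also \cite{DS}.) In dimension two the transform is the middle convolution with the character $-1$. An irreducible local system $V$ is transformed into an irreducible local system $V'$ of full support, unless $V$ is a \emph{Kummer system}, that is, the square root of a linear form. The local monodromies $T$ and $\tau$ at corresponding lines are related as follows: $\tau$ acts on $V'/V'^\tau$ as $-T$ acts on $V/V^T$.
\end{enumerate}
In particular, $\Gamma$ is the monodromy group of the Fourier transform of $\bV|_\Pi$. A \emph{rotation} will mean an orthogonal map whose fixed space has codimension two.

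\begin{lemma}\label{lem:gamma}
The local system $\bV_\R$ is irreducible. Its complex constituents are pairwise nonisomorphic, and each of them contributes a nonzero summand to $U_\C$. The group $\Gamma$ is irreducible on $U_\R$, contains $-1$, and is generated by its local monodromies, which are reflections and rotations of order $3$, $4$ or $6$.
\end{lemma}
\begin{proof}
The local system $\bV$ is semisimple and its isotypic components are subvariations \cite{De}. So its complex constituents are Galois conjugate. By the Zariski--Lefschetz theorem they remain irreducible on $\Pi$. If they were Kummer systems, we would have $T=-1$, contradicting Lemma \ref{lem:local}. Thus (ii) applies to all of them.

Each $\tau$ has finite order, so it has no eigenvalue $1$ on $U/U^\tau$, and $T$ has no eigenvalue $-1$. Since $T$ is integral and quasi-unipotent, Lemma \ref{lem:local} shows that it is a transvection, or the sum of the identity and a $2\times2$ block of order $3$, $4$ or $6$. This gives the description of $\tau$. Now $T$ is nontrivial on every constituent, and its nontrivial block is indecomposable over $\R$, with no repeated summand over $\C$. This proves the statements about $\bV$, and the irreducibility of $\Gamma$ follows from (i). The product of the local monodromies is the monodromy $-1$ along the rays.
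\end{proof}

It follows that $\cN$ is the intermediate extension of a rational local system $\bL$, irreducible over $\R$, on an open part of the cone over an irreducible variety $Y\subset\bP(B^*)$.

\begin{lemma}\label{lem:Y}
The variety $Y$ lies in no hyperplane. If $\dim Y\geq2$, then $G$ is irreducible on $U_\R$, and $\p_\xi s\not\equiv0$ for all $\xi\notin\C p$.
\end{lemma}
\begin{proof}
If $Y\subset\xi^\perp$ with $\xi\ne0$, then $\bV$ and $D$ are invariant under translation by $\C\xi$. A period map on $\C$ is constant, so $\p_\xi$ preserves $\tF$. By \eqref{eq:sections}, $\p_\xi\p_\eta\lambda=0$ for all $\eta\in B$. Then $\p_\xi\lambda$ is flat and of degree $-1/2$, hence zero, which contradicts \eqref{eq:lambda}.

The module $\cM/\p_p\cM$ on $B/\C p$ has generic fiber $U_\C$, and its Fourier transform is $\cN/p\cN$. Since $p$ is general, the latter is the intermediate extension of $\bL|_{p^\perp}$. If $\dim Y\geq2$, this local system is irreducible over $\R$ by the Lefschetz theorem for fundamental groups. Hence $G$ is irreducible on $U_\R$, and $\cM/\p_p\cM$ has no torsion, as $U\ne0$. So $\p_\xi s\equiv0$ means that $\xi\lambda\in p\cN$.

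Over a dense open part of the cone, $\cN$ has a filtration whose graded pieces are vector bundles on the cone, and the leading term of $\lambda$ does not vanish. Therefore $\xi\lambda\in p\cN$ forces $\xi$ to vanish on $Y\cap p^\perp$. This general hyperplane section spans $p^\perp$, so $\xi\in\C p$.
\end{proof}

\section{The Weyl group of a quadratic system}

We write $O_2(W)$ for the largest normal $2$-subgroup of a finite group $W$.

\begin{prop}\label{prop:weyl}
There is an irreducible Weyl group $W\subset O(U)$ which contains $\Gamma$ and is normalized by $G$, such that
$$[G,W]\subset O_2(W)\qquad\text{and}\qquad |W/O_2(W)|\leq|GL_{2r}(\mathbb F_2)|.$$
\end{prop}
\begin{proof}
Let $\bV_\Z$ be a lattice in $\bV$ and put $A:=H_1(\ell\setminus D,\bV_\Z)$. By Poincar\'e duality, $A$ maps onto a lattice $\Lambda\subset U$. Since $-1\equiv1\pmod2$, the reduction $\bar\bV:=\bV_\Z/2$ descends to $\bP(B)\setminus\bP(D)$. Let $L^\circ:=\bP(\Pi)\setminus\bP(D)$, so that $\ell\setminus D=L^\circ\setminus[p]$. Then $A/2A$ embeds in the middle term of the exact sequence
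$$\bar\bV_{[p]}\longrightarrow H_1(L^\circ\setminus[p],\bar\bV)\longrightarrow H_1(L^\circ,\bar\bV).$$
The loops defining $\Gamma$ keep $L^\circ$ fixed, so they act trivially on the right term. The loops defining $G$ keep $p$ fixed, so they act trivially on the left term. Consequently, if
$$\Lambda':=2\Lambda+\sum_{\gamma\in\Gamma}(\gamma-1)\Lambda,$$
then $G$ acts trivially on $\Lambda'/2\Lambda$, and this space has dimension at most $2r$.

Let $W$ be generated by the orthogonal reflections $\tau$ with $(\tau-1)\Lambda\subset\Lambda'$. It is a Weyl group, it is normalized by $G$, and it contains the reflections of $\Gamma$. Let $\gamma\in\Gamma$ be a rotation of order $3$, $4$ or $6$, with eigenvalue $\zeta\neq1$. The orthogonal projection of $\Lambda$ to the plane of $\gamma$ can be identified with the principal ideal domain $\Z[\zeta]$. The reflections $z\mapsto\bar z$ and $z\mapsto\zeta\bar z$ of this plane are trivial modulo $\zeta-1$. So they satisfy $(\tau-1)\Lambda\subset(\gamma-1)\Lambda$, and their product $\gamma$ lies in $W$. Thus $\Gamma\subset W$, and $W$ is irreducible.

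The group $W$ acts trivially on $\Lambda/\Lambda'$. The kernel of its action on $\Lambda'/2\Lambda$ is therefore unipotent modulo two and, being finite, is a $2$-group. This kernel contains $[G,W]$, which proves both assertions.
\end{proof}

A subgroup of $O(U_\R)$ is \emph{monomial} if it preserves a frame, that is, a set of $m$ orthogonal lines. We recall some facts about $F_4$. The twelve long root lines form three frames, lines in different frames meeting at $60^\circ$, and the same holds for the short ones. The action on these two triples gives a surjection $W(F_4)\to\fS_3\times\fS_3$. Its kernel $\Xi=O_2(W(F_4))$ is extraspecial of order $32$. Besides $\pm1$, it contains twelve elements with square $-1$ and eighteen involutions. Each of these involutions is diagonal, with two entries $-1$, in one of the three long frames.

\begin{cor}\label{cor:groups}\
\begin{enumerate}
\item If $r=2$, then $\Gamma$ is monomial or $W$ is of type $G_2$ or $F_4$.
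\item If $\dim Y\geq2$, then $m\in\{1,2,4\}$ and $G$ is monomial. If moreover $m=4$, then $\Gamma$ is monomial or $G\subset\Xi$.
\end{enumerate}
\end{cor}
\begin{proof}
As $-1\in W$, the type of $W$ is $A_1$, $B_m$, $D_m$ with $m$ even, $G_2$, $F_4$, $E_7$ or $E_8$. The first three are monomial. For $E_7$ and $E_8$ we have $O_2(W)=\{\pm1\}$ and $|W|/2>|GL_4(\mathbb F_2)|$. This proves (1).

For (2), note that $W(B_2)$ and $W(G_2)$ are maximal finite subgroups of $GL_2(\Z)$, so they contain $G$ in these cases. For $G_2$, $E_7$ and $E_8$, the group $G$ lies in $W$ and is central modulo $\pm1$, so $G=\{\pm1\}$. For $B_m$ and $D_m$ with $m=3$ or $m\geq5$, it lies in $W(B_m)$ and its image in $\fS_m$ is central, so it is diagonal. Both conclusions contradict Lemma \ref{lem:Y}.

There remain $A_1$ and $B_2$, where $G$ is monomial, and $D_4$, $B_4$ and $F_4$. In the last three cases $GW\subset W(F_4)$; for type $F_4$ this uses that $G$ acts trivially on $W/\Xi$, and so cannot exchange long and short roots. The image of $W$ contains a factor $\fS_3$. Since $[G,W]$ is a $2$-group, $G$ projects trivially to this factor, so it is monomial. If $W=W(F_4)$, this applies to both factors and $G\subset\Xi$. Otherwise $\Gamma\subset W$ is monomial.
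\end{proof}

\section{Systems related to curves}

\subsection{Recovering the curve}
Let $C$ be a smooth projective curve of genus $g$, let $\cO(1)$ be a line bundle of degree $d>0$ on it, and let $B_1\subset H^0(C,\cO(1))$ be free of base points. Consider a rational local system $\bL_1$ of rank $\rho$ on the cone over $C$, with finitely many rays removed. We assume that its monodromy is finite, and equal to $-1$ along the rays. Let $\tau_j$ be its local monodromies, and put $\delta_j:=\rk(\tau_j-1)$ and $\delta:=\sum\delta_j$.

For general $b\in B_1$, the slice $\{b=1\}$ of the cone is $C$ minus $d$ points. The spaces $H^1(C,j_*(\bL_1|_{b=1}))$ form a local system $\Rad(\bL_1)$ on an open part of $B_1$, and
\begin{equation}\label{eq:rank}
\rk\Rad(\bL_1)=\rho(2g-2+d)+\delta.
\end{equation}
A \emph{twisted form} of degree $\beta\in\frac12+\Z$ is a homogeneous holomorphic section $\phi$ of $\bL_1\otimes K_C$ on the cone, with poles of order less than $1$ along the removed rays. It gives a section $[\phi b^{-\beta}]$ of $\Rad(\bL_1)\otimes\cO$.

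\begin{lemma}\label{lem:rad}
The local system $\Rad(\bL_1)$ carries a variation of Hodge structure of weight one. Its $(1,0)$-classes correspond bijectively, by $\phi\mapsto[\phi b^{-1/2}]$, to the twisted forms of degree $1/2$. These sections are locally square integrable on $B_1$. The cohomology of $\Rad(\bL_1)$ on a general affine line is of type $(1,1)$.
\end{lemma}
\begin{proof}
Fix a general $b_0$ and a finite cover $C'\to C$ which trivializes $\bL_1|_{b_0=1}$. Then $\Rad(\bL_1)$ is a direct summand of a sum of copies of the first cohomology of the double covers $z^2=b/b_0$ of $C'$. This gives the Hodge structure and the holomorphic forms. The squared norm $\int_C|\phi|^2/|b|$ is locally integrable in $b$ by Fubini's theorem. Over a line, the total space $z^2b_0=w+tp$ is birational to $C'\times\bP^1$, so it has no nonzero square integrable holomorphic two-form.
\end{proof}

We apply this in two situations. In the first, $B_1=\Pi$ and $C=\bP(\Pi^*)$, and $\bL_1$ is the Fourier transform of $\bV|_\Pi$. In the second, $\dim Y=1$, and we take $B_1=B$ and $\bL_1=\bL$, with $C$ the normalization of $Y$. Here $\bL$ has finite monodromy as well, because by (i) the space $U_{p,w}$ is the direct sum of the stalks of $\bL$ at the points of the cone where $p=0$ and $w=1$.

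\begin{prop}\label{prop:theta}
In both situations $\bV|_{B_1}=\Rad(\bL_1)$, and there is a twisted form $\theta$ of degree $-1/2$ such that
$$\lambda(b)=[\theta\,b^{1/2}]\qquad(b\in B_1).$$
No component $\theta_v=(\theta,v)$, with $v$ a nonzero real vector, vanishes identically.
\end{prop}
\begin{proof}
The equality of local systems is Fourier inversion. On each complex constituent, the two variations of Hodge structure differ by a shift of types \cite[Prop.~1.13]{De}. This would shift the type of the corresponding nonzero summand of $U_\C$. By Lemmas \ref{lem:11} and \ref{lem:rad}, the shift is zero.

The twisted forms of degree $1/2$ now give an $r$-dimensional space of sections of $\tF|_{B_1}$ of degree $-1/2$. As in \eqref{eq:sections}, these are all such sections. So $\p_\xi\lambda=\frac12[\phi_\xi b^{-1/2}]$, with $\phi_\xi$ linear in $\xi$. Symmetry of the second derivatives gives $[\psi b^{-3/2}]=0$ for $\psi=\eta\phi_\xi-\xi\phi_\eta$ and all $\xi,\eta\in B_1$.

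A twisted form $\psi$, multiplied by the invariant form along the rays, is a section of the intermediate extension of $\bL_1$. Integration against $e^{-b}$ along the rays shows that its Fourier transform is a nonzero constant times $[\psi b^{-3/2}]$. The intermediate extension of $\cV|_{B_1}$ has no torsion, so $\psi=0$. Hence $\theta:=\phi_\xi/\xi$ does not depend on $\xi\in B_1$. It is a twisted form since $B_1$ has no base points, and Euler's identity gives $\lambda=[\theta b^{1/2}]$. The last assertion holds because $\bL_1$ is irreducible over $\R$.
\end{proof}

For any rational $v\ne0$, the conjugates of $v$ span $\bL_1$. So the action variables on $B_1$ are the periods of $\sqrt{q_b}$, where $q_b:=b\theta_v^2$. This is a quadratic differential, with at most simple poles, on the cover of $C$ defined by the stabilizer of $\pm v$.

\subsection{Hitchin systems}\label{sec:hit}

\begin{prop}\label{prop:hitchin}
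Suppose that $\dim Y=1$. If $r\geq3$, then $\bL$ has rank one. If $\bL$ has rank one, the system is of type {\rm(A)}.
\end{prop}
\begin{proof}
The product of the $N$ conjugates of $\theta_v$ is a nonzero meromorphic section of $K_C^N(-N/2)$. At the $j$-th singular point its pole has order at most $N\delta_j/2$. This bound is strict if $\delta_j\geq2$, and also if $\delta_j=1$ and $\tau_j$ fixes $v$. Comparing degrees, and choosing $v$ suitably, we obtain
\begin{equation}\label{eq:delta}
\delta\geq4-4g+d,\quad\text{strictly if $\rho\geq2$ and $\delta>0$.}
\end{equation}
Suppose that $r\geq3$ and $\rho\geq2$. Then $d\geq2$, and \eqref{eq:rank} gives
$$2r\geq2(2g-2+d)+\delta\geq3d,$$
strictly if $g=0$. But $r\leq h^0(\cO(1))$ by Lemma \ref{lem:Y}, so $r\leq d+1$ if $g=0$ and $r\leq d$ otherwise. This is a contradiction.

Now let $\rho=1$, and let $P$ be the set of the $k=\delta$ singular points. Then $b\mapsto b\theta^2$ embeds $B$ in $H^0(K_C^2(P))$, and $2r=2g-2+d+k$. We claim that $\cO(1)$ is nonspecial. For $r=2$ this is clear, as $C=\bP^1$. If $r\geq3$ and $\cO(1)$ is special, then $g\geq3$, while Clifford's inequality $2r\leq d+2$ gives $g\leq2$. This proves the claim. Hence $r\leq d+1-g$, that is, $d\geq4g-4+k$. By \eqref{eq:delta} equality holds, so $r=3g-3+k$ and $B=H^0(K_C^2(P))$.
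\end{proof}

The next lemma makes no assumption on $Y$.

\begin{lemma}\label{lem:monomial}
If $\Gamma$ is monomial and $m\geq2$, then $r\neq2$ and $(r,m)\ne(3,4)$.
\end{lemma}
\begin{proof}
Take $B_1=\Pi$. The invariant frame $\R e_1,\dots,\R e_m$ defines a connected cover $Z\to\bP^1$ of degree $m$, and $\bL_1\otimes\R$ is the direct image of a rank one system. Let $g$ be the genus of $Z$ and let $k$ be the number of singular points of this system. The quadratic differentials $q_b=b\theta_{e_1}^2$ on $Z$ have at most simple poles at these points and are regular elsewhere. By \eqref{eq:rank} and \eqref{eq:delta}, applied to $Z$,
$$2r=2g-2+m+k,\qquad m\leq4g-4+k.$$
If $r=2$ or $(r,m)=(3,4)$, this leaves only $(g,k)=(1,2)$ and $(2,0)$. In both cases $Z$ has a nontrivial involution which fixes all quadratic differentials with the allowed poles. It fixes the ratios $q_b/q_{b'}$, so it acts over $\bP^1$. Thus $\theta_{e_i}=\pm\theta_{e_j}$ for some $i\ne j$, contradicting Proposition \ref{prop:theta}.
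\end{proof}

\subsection{Two degrees of freedom}\label{sec:two}
Let $r=2$ and $m\geq2$, so that $B=\Pi$, $Y=\bP^1$, $\rho=m$ and $\delta=m+4$. By Corollary \ref{cor:groups} and Lemma \ref{lem:monomial}, $\Gamma$ is not monomial and $W$ is of type $G_2$ or $F_4$. Write $\theta=\vt\,(y_1dy_2-y_2dy_1)$, where $\vt$ has degree $-5/2$.

The locally bounded algebraic sections of $\bL\otimes\cO$ form a reflexive, hence free, graded module over $\C[y_1,y_2]$. Its generators have degrees at least $1/2$. The sum of these degrees is $\delta/2=m/2+2$, because their determinant vanishes to order $\delta_j/2$ on the $j$-th line. The dual module consists of the sections with poles of order less than $1$, so it contains $\vt$. The degrees must therefore be $1/2,\dots,1/2,5/2$, and $\vt$ belongs to the dual basis. We obtain sections $u_1,\dots,u_{m-1}$ of degree $1/2$ which form, near every ray, a basis of the bounded sections orthogonal to $\vt$.

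\begin{prop}\label{prop:G2}
If $W$ is of type $G_2$, the system is of type {\rm(G)}.
\end{prop}
\begin{proof}
Choose complex coordinates in which $W$ is generated by the exchange of the coordinates and by $\mathrm{diag}(\zeta,\zeta^{-1})$, where $\zeta=e^{\pi i/3}$. Write $u_1=(z,z')$. The invariants $h:=zz'$ and $R:=(z^6+z'^6)/2$ are forms of degrees $1$ and $3$.

The sextic $4(R^2-h^6)=(z^6-z'^6)^2$ is nonzero by irreducibility. It vanishes at each singular point of $\bL$, and at least doubly if the local monodromy is a rotation. As $\delta=6$, its square root is a constant times the determinant of the basis above. So $\vt$ is a constant times $(z,-z')/\sqrt{R^2-h^6}$. The function $x:=z^2+z'^2$ satisfies
$$x^3-3h^2x=2R,\qquad 4(R^2-h^6)=(x^2-4h^2)(x^2-h^2)^2.$$
It defines a connected triple cover of $\bP^1$ with total ramification $\delta=6$, so this cubic is smooth. For a suitable root $v$ we have, up to constant factors,
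$$\theta_v^2=\frac{(z-z')^2(y_1dy_2-y_2dy_1)^2}{R^2-h^6}
=\frac{(y_1dy_2-y_2dy_1)^2}{(x+2h)(x^2-h^2)^2}=\frac{\Omega^2}{x+2h}.\qedhere$$
\end{proof}

We recall that, on each smooth member of the Hesse pencil $\langle\sum x_i^3,\,x_1x_2x_3\rangle$, multiplication by $-2$ is given by the Desboves map
$$\nu(x)=\big(x_1(x_2^3-x_3^3):x_2(x_3^3-x_1^3):x_3(x_1^3-x_2^3)\big).$$
The quartic in (F) is $l\circ\nu=0$. The configuration of twelve points used in the next proof is the one by which Lam motivates his construction \cite[\S1.5]{La}.

\begin{prop}\label{prop:F4}
If $W$ is of type $F_4$, the system is of type {\rm(F)}.
\end{prop}
\begin{proof}
\emph{Step 1: the local monodromies.} The product of the $\vt_\alpha^2$ over the twelve long root lines is a nonzero rational function of degree $-60$, and so is the product over the short ones. Counting the roots moved by $\tau_j$ gives the following bounds for the orders of their poles.
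$$\begin{array}{l|c|c|c}
\tau_j&\delta_j&\text{long}&\text{short}\\\hline
\text{long reflection}&1&9&6\\
\text{short reflection}&1&6&9\\
\text{rotation of order }4&2&15&15\\
\text{rotation of order }3&2&16\text{ or }12&12\text{ or }16
\end{array}$$
The last two entries of a row add up to $15\delta_j$, except in the last row, where they add up to $28$. Since $15\delta=120$, there is no rotation of order $3$ and all bounds are attained. If $n$ rotations of order $4$ occur, there are $4-n$ reflections of each kind.

\emph{Step 2: a plane quartic.} Not being monomial, $\Gamma$ is transitive on the three long frames. Suppose that an orbit of long root lines contains $k$ lines of each frame. By irreducibility, the sum of the orthogonal projections onto these lines is the scalar $3k/4$. Evaluating it on one of the lines gives $1+2k/4=3k/4$, so $k=4$. The long root lines thus define a connected cover $C\to\bP^1$ of degree $12$.

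The three kinds of local monodromy have cycle types $2^41^4$, $2^31^6$ and $4^22^11^2$, so $C$ has genus $3$. Call a cycle \emph{negative} if going around it changes the sign of the root. Each long reflection and each rotation has exactly one negative cycle, and the short reflections have none. This gives a set $P\subset C$ of four points. By degrees, the divisor of $q_b=b\theta_\alpha^2$ is the fiber $\{b=0\}$ minus $P$.

The squares $(u_i,\alpha)^2$ are sections of a line bundle of degree $12$ on $C$ which vanish on $P$. Hence the independent functions $(u_i,\alpha)$ define a net of degree at most $4$, which must be the canonical system. On a general fiber it is the projection of the roots from the point $[\vt]$. As $\vt$ lies in no proper real subspace, three roots $\alpha$, $\beta$, $\alpha+\beta$ have distinct collinear images. So the image is not a conic, and $C$ is embedded as a smooth quartic.

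\emph{Step 3: four triangles.} Let the long roots be $\pm e_i\pm e_j$, and let $\e$ be a local coordinate at a singular point. We use that $\vt$ has a pole of maximal order there, by Step 1.

At the reflection in $e_1$, the span of the $u_i$ has a basis $u'_j=e_j+O(\e^{1/2})$, $j=2,3,4$. The line $u'_4=0$ passes through the two ramification points $\{e_1\pm e_2\}$ and $\{e_1\pm e_3\}$ and through the two points $e_2+e_3$ and $e_2-e_3$. The same holds with the indices permuted. So the triangle $u'_2u'_3u'_4=0$ cuts out the fiber.

At a rotation of the plane $\langle e_1,e_2\rangle$, there is a basis
$$u'_0=\e^{1/4}(e_1\pm ie_2)+O(\e^{3/4}),\qquad u'_j=e_j+O(\e^{3/4})\quad(j=3,4).$$
The fiber is $2V_0+4V_3+4V_4+V_++V_-$, where $V_0$, $V_j$ and $V_\pm$ are the cycles of $e_1+e_2$, $e_1+e_j$ and $e_3\pm e_4$. The lines $u'_0$, $u'_3$ and $u'_4$ cut out
\begin{equation}\label{eq:sides}
V_3+V_4+V_++V_-,\qquad3V_4+V_0,\qquad3V_3+V_0.
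\end{equation}
Again the fiber is cut out by a triangle. In both cases the vertices lie on $C$.

\emph{Step 4: the Hesse pencil.} The map $C\to\bP^1$ is therefore given by a pencil of cubics which has no base point on $C$ and contains four triangles. No vertex is a base point, so there are nine distinct base points and the general member is smooth. Each of the twelve sides contains three base points, which accounts for all $36$ pairs. For a base point $a$, the other eight thus fall into four pairs with sum $-a$ on a smooth member, with a flex as origin. All nine have sum zero, so $3a=0$. Hence the pencil is the Hesse pencil.

The quartics through its twelve vertices are exactly the $l\circ\nu$. Indeed, those through the nine points $x_1^3=x_2^3=x_3^3$ form a space of dimension six, on which the three coordinate points impose independent conditions. So $C$ is as in (F), and it remains to show that $P\subset\{l=0\}$.

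At a long reflection the cubic is smooth. If $\alpha$ is the root of the reflection, a collinear triple $\alpha,\beta,\alpha+\beta$ tends to $a,a',a'$, with $a\in P$ and $a'\in C$. Then $a=\nu(a')$, so $l(a)=0$. At a rotation the point of $P$ is $V_0$. Using a symmetry of the pencil, which commutes with $\nu$, we may take $V_3=(1:0:0)$ and $V_0=(0:0:1)$. The tangent to $C$ at $V_3$ is $c_2x_2=c_3x_3$. By \eqref{eq:sides} it passes through $V_0$, so $l(V_0)=c_3=0$.
\end{proof}

\section{Systems related to cubic surfaces}

\subsection{Recovering the surface}

\begin{prop}\label{prop:surface}
If $\dim Y\geq2$, then $r=4$, $Y=\bP^3$, and $\bL$ is the rank one local system $\sqrt f$, where $f=0$ is a smooth cubic surface.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Y} and Corollary \ref{cor:groups}, $G$ acts transitively on a set $\{\pm e_1,\dots,\pm e_m\}$, where the $e_i$ are orthonormal and $m\in\{1,2,4\}$. Let $X\to B/\C p$ be the corresponding normal finite cover, of degree $2m$. Put $s_1:=(s,e_1)$, and let $\mu=(\mu_1,\dots,\mu_{r-1})$ be its gradient. By Lemmas \ref{lem:bounded} and \ref{lem:Y}, the $\mu_i$ are linearly independent regular functions on $X$, homogeneous of degree $1/2$.

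Restricting $X$ to a general plane of $B/\C p$ and dividing by the scaling, we get a smooth connected curve $Z$ of degree $m$ over $\bP^1$. The $\mu_i$ remain independent each time we cut by a general hyperplane, since a function of degree $1/2$ cannot be divisible by a linear form. Their products are sections of $\cO_Z(1)$. So they define a linear system of dimension $r-2$ on $Z$, whose moving part has a degree $n$ satisfying
\begin{equation}\label{eq:n}
2\leq2(r-2)\leq2n\leq m-\kappa.
\end{equation}
Here $\kappa$ is the number of points of $Z$ at which $\mu$ vanishes. Every negative cycle of a local monodromy gives such a point. Three cases remain.

\emph{Case $(r,m)=(3,2)$.} Here $n=1$ and $Z=\bP^1$. The coordinates of $B/\C p$ are quadratic forms in $\mu_1,\mu_2$ without common zero, which we may take to be $\mu_1^2$ and $\mu_2^2$. Then $G\cong(\Z/2)^2$ is reducible, a contradiction.

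\emph{Case $(r,m)=(3,4)$.} By Lemma \ref{lem:monomial} and Corollary \ref{cor:groups}, $G\subset\Xi$. So \eqref{eq:n} applies to each of the three long frames, and in each of them the local monodromies have at most two negative cycles in total. They generate $G$ and their product is $-1$. None of them is $-1$, and one of order $4$ would be the only nontrivial one, which is impossible. So they are involutions, at most one for each frame. Then $G$ is generated by $-1$ and two involutions, and it is reducible in dimension four. This is again a contradiction.

\emph{Case $(r,m)=(4,4)$.} Here $\kappa=0$ and $\mu$ embeds $Z$ as a conic. We claim that there is no nontrivial quadratic relation $Q(\mu)=0$ on $X$. Such a $Q$ would be the equation of the conic. Differentiating the relation shows that the Hessian of $s_1$ kills the vector $v:=\nabla Q(\mu)$. So $\mu$ is constant along the lines $w+tv$, and at $v+w/t$ one of its branches equals $t^{-1/2}\mu(w)$. Letting $t\to\infty$, we see that $\mu$ vanishes at a point of $X$ over $v$. The points $[v]$ fill a conic in $\bP(B/\C p)$, which meets every line. This contradicts $\kappa=0$.

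The functions of degree $1$ on $X$ form a space of dimension at most $1+h^0(\cO_Z(1))=6$. By the claim it is spanned by the $\mu_i\mu_j$. So $w=\Phi(\mu)$ for a quadratic map $\Phi:\C^3\to\C^3$. The function $s_1=\frac23\langle\mu,w\rangle$ separates the eight sheets of $X$, by irreducibility of $G$. Hence $\Phi$ has degree $8$, so it is finite and $X=\C^3$.

It follows that $\cM/\p_p\cM$ is the part of the direct image of $\cO$ by $\Phi$ which is odd under $\mu\mapsto-\mu$. Its Fourier transform is given, at a general point $y$, by the Gaussian integral
$$\int e^{-y(\Phi(\mu))}\,d\mu=\mathrm{const}\cdot\det(y\circ\Phi)^{-1/2},$$
and $\det(y\circ\Phi)$ is a nonzero cubic form on $p^\perp$. As $p$ is general, $Y=\bP^3$ and $\bL=\sqrt f$, with $f$ reduced of degree at most $3$.

Finally, $\cN$ is a submodule of $f^{1/2}\C[y,1/f]$. The Fourier transform of the latter has generic rank $|\chi(\{b=1\}\setminus\{f=0\})|$, with $b$ general. By \cite[Thm.~1]{DP}, this number is the degree of the gradient map of $f$ on $\bP^3$. It is at most $8$, with equality only if $f$ is a smooth cubic. Since $\bV$ has rank $8$, equality holds.
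\end{proof}

\subsection{The system attached to a cubic surface}

\begin{prop}\label{prop:S}
Let $f=0$ be a smooth cubic surface. Then {\rm(S)} defines a complete indecomposable quadratic system with $\bL=\sqrt f$. Up to isogeny, it is the only one with this $\bL$.
\end{prop}
\begin{proof}
Put $\Psi:=f-bz^2$ and $X_b:=\{\Psi=0\}\subset\bP^4$. This threefold is smooth unless $b$ lies on the cone $D$ over the dual surface. Let $\bV_b$ be the part of $H^3(X_b,\Q)(1)$ which is odd in $z$. The open set $b(y)\ne0$ of $X_b$ is the double cover $z^2=f$ of $\{b=1\}$. Its complement is a cone, on whose cohomology the involution acts trivially. By (i), $\bV$ is the Fourier transform of $\sqrt f$. In particular it is irreducible over $\C$.

By \cite{Gr}, $F_b$ consists of the classes $\Res\xi\Omega_4/\Psi^2$ with $\xi\in B$, and it has dimension four. Moreover, $\Omega_4$ times
$$\frac{\p}{\p z}\Big(\frac{\xi z}{\Psi^2}\Big)=\frac{\xi}{\Psi^2}+\frac{4b\xi z^2}{\Psi^3}$$
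is exact. So $\lambda:=\Res b\Omega_4/\Psi^2$ satisfies
$$\p_\xi\lambda=\Res\Big(\frac{\xi}{\Psi^2}+\frac{2b\xi z^2}{\Psi^3}\Big)\Omega_4=\frac12\Res\frac{\xi\,\Omega_4}{\Psi^2},$$
which proves \eqref{eq:lambda}.

At a general point of $D$, the threefold acquires two ordinary double points, and the periods of these residues grow at most logarithmically. So the $\p_\xi\lambda$ are sections of $\tF$. For fixed $p$, the local system $U$ is the Fourier transform of $\sqrt f|_{p^\perp}$, so it is irreducible over $\C$. As above, it is the odd part of $H^2$ of the smooth cubic surface $\{f=wz^2,\ p=0\}$, so its monodromy is finite. Its Hodge decomposition is then flat, hence reduced to the type $(1,1)$. By Lemma \ref{lem:11}, the system is complete.

Another system with the same $\bL$ has the same $\bV$, and the same $F$ by \cite[Prop.~1.13]{De}. By \eqref{eq:sections}, its section $\lambda'$ satisfies $\p_\xi\lambda'=\p_{J\xi}\lambda$ for some $J\in GL(B)$. If $\xi$ is an eigenvector with eigenvalue $c$, then $\xi(\lambda'-c\lambda)=0$ in the torsion free module $\cN$. So $\lambda'=c\lambda$, and $c$ is absorbed by rescaling $B$.
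\end{proof}

\section{Main result}

\begin{thm}\label{thm:main}
Every complete quadratic system is isogenous to a product of indecomposable systems, each of which is of type {\rm(A)}, {\rm(G)}, {\rm(F)} or {\rm(S)}.

Conversely, all data of types {\rm(A)} and {\rm(S)}, and general data of types {\rm(G)} and {\rm(F)}, define complete indecomposable quadratic systems. Two of these systems which have different types are not isogenous.
\end{thm}
\begin{proof}
By Lemma \ref{lem:product} and the discussion following it, we may assume that the system is indecomposable and that $r\geq2$. Then $\dim Y\geq1$ by Lemma \ref{lem:Y}. If $\dim Y\geq2$, Propositions \ref{prop:surface} and \ref{prop:S} give type (S). If $\dim Y=1$, Proposition \ref{prop:hitchin} gives type (A), unless $r=2$ and $m\geq2$. In that case Propositions \ref{prop:G2} and \ref{prop:F4} give type (G) or (F).

We turn to the converse, which for (S) is Proposition \ref{prop:S}. For (A), the case $r=1$ is clear, and the cases $(g,k)=(1,2)$ and $(2,0)$ are pulled back from $(0,5)$ and $(0,6)$. Otherwise $K_C^2(P)$ embeds $C$, and the square root of the tautological quadratic differential is a twisted form $\theta$ with values in a rank one system $\bL_1$. For (G) and (F) we work on $\bP(B^*)=\bP^1$. We take for $\bL_1$ the dual of the $\Q$-span of the branches of $\sqrt{q_b/b}$, where $q_b$ is the differential corresponding to $b\in B$, and for $\theta$ the tautological twisted form.

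In each case $\lambda=[\theta b^{1/2}]$ has $r$ independent derivatives $\frac12[\xi\theta b^{-1/2}]$, all of type $(1,0)$. By Lemmas \ref{lem:rad} and \ref{lem:11}, it defines a complete system as soon as \eqref{eq:rank} is at most $2r$. For (A), this rank is $6g-6+2k$. For (G), the formulas in the proof of Proposition \ref{prop:G2} show that $\rho=2$, with a reflection at each of the six roots of $R^2-h^6$. For (F), Proposition \ref{prop:app} below gives $\rho=4$ and $\delta\leq8$. So the rank is at most $4$ in both cases.

A Kummer system carries no nonzero twisted form of degree $-1/2$, so it is not a summand of $\bL_1$ in types (G) and (F). Hence, in all three types, the Fourier transform of $\bV$ is $\bL_1$. For (A) it is irreducible. For (G) and (F) it has full support, which is not the case for a product. So the systems are indecomposable. Finally, for $r\geq2$ the isogeny invariant $(\dim Y,\rk\bL)$ takes the values $(1,1)$, $(1,2)$, $(1,4)$ and $(3,1)$ on the four types.
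\end{proof}

\begin{cor}
A complete indecomposable quadratic system with $r=3$ or $r\geq5$ degrees of freedom is isogenous to the rank two Hitchin system of a pointed curve. The curve can be taken to be the projectivized support of the Fourier transform of its Picard--Fuchs equations.
\end{cor}

\section{Appendix: The monodromy of type (F)}

The following result is due to Lam \cite{La}, whose argument uses the lines on an auxiliary cubic surface. We include a proof by elliptic functions.

\begin{prop}\label{prop:app}
For general $l$, the branches of $\sqrt{q_b/b}$ in {\rm(F)} span over $\Q$ a local system of rank $4$. It has at most eight nontrivial local monodromies, and these are reflections.
\end{prop}
\begin{proof}
The quartic $C=\{l\circ\nu=0\}$ is irreducible by Bertini's theorem. Let $E=\{f_0=0\}$ be a general member of the Hesse pencil $\langle f_0,f_1\rangle$. The fiber $C\cap E$ consists of the twelve points $a$ with $l(-2a)=0$. They fall into three blocks of four, according to the value of $-2a$. Up to a common constant, the two branches $\pm\vt_a$ at $a$ satisfy
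$$\vt_a^2=\frac{f_1^3}{l}\Big(\frac{\Omega_E}{d(l\circ\nu)}\Big)^2(a).$$
Parametrize $E$ by theta functions of $z$, and choose one point in each block so that $a_1+a_2+a_3=0$. In terms of the Weierstrass function $\sigma$, and up to constants,
$$\Omega_E=dz,\quad f_1=\sigma(3z),\quad l=\prod_i\sigma(z+2a_i),\quad l\circ\nu=\prod_i\sigma(2a_i-2z).$$
Put $d_1:=a_2-a_3$, $d_2:=a_3-a_1$ and $d_3:=a_1-a_2$, so that $3a_1=d_3-d_2$. We use the identities $\sigma(2u)=-\wp'(u)\sigma(u)^4$ and $\sigma(u+v)\sigma(u-v)=(\wp(v)-\wp(u))\sigma(u)^2\sigma(v)^2$. Up to sign and to factors invariant under cyclic permutation, they give
$$\vt_{a_1}=\frac{\sigma(d_3-d_2)\,\sigma(2d_1)}{\sigma(d_1)}=\wp'(d_1)\big(\wp(d_2)-\wp(d_3)\big).$$
Since $d_1+d_2+d_3=0$, the addition theorem yields
\begin{equation}\label{eq:three}
\vt_{a_1}\pm\vt_{a_2}\pm\vt_{a_3}=0.
\end{equation}

The branches can be singular only at the four triangles and at the four members tangent to $\{l=0\}$. The four points of tangency form $C\cap\{l=0\}$. At a tangent member, the block containing the point of tangency is unramified, and exactly one of its four sheets has a pole. Since the monodromy is transitive on the sheets and preserves the partition into blocks, it follows that $\vt_a\ne\pm\vt_{a'}$ for distinct $a,a'$ in a block.

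Give the span an invariant inner product, normalized so that the branches have square length $2$. By \eqref{eq:three}, branches from different blocks have product $\pm1$. By \eqref{eq:three} again, two branches from distinct points of one block have an even product, so they are orthogonal. The projection of any other branch to the span of a block then has square length $2$. So a single block spans, and the rank is $4$.

At a tangent member, the local monodromy fixes three orthogonal branches. At a triangle, each side meets $C$ in two simple points other than the vertices, so the local monodromy fixes six pairs of branches, and these span at least a hyperplane. In both cases it is a reflection or the identity.
\end{proof}

\end{document}
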